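\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\qm}{q_{\max}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Shock-free flows near the speed of sound]{Nonexistence of Shock-Free Potential Flows Past a Profile Near the Speed of Sound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Transonic flow, shock-free airfoil, equations of mixed type, Riemann invariants, transonic similarity}
\subjclass[2020]{76H05, 35M10, 35L67, 35Q31}

\begin{abstract}
We consider steady plane potential flows of a polytropic gas past an arbitrary profile. We prove that a profile of frontal height $h>0$ and diameter $d$ admits no shock-free flow when the Mach number $M_\infty$ at infinity exceeds $1-c\,(h/d)^{2/3}$. The constant $c>0$ depends only on the adiabatic exponent, and the power $2/3$ is optimal. Nothing is assumed about the regularity or symmetry of the profile, or about the sonic set. For $M_\infty\le1$ we also bound the circulation of a shock-free flow by a multiple of $d(1-M_\infty)$. The proof combines a one-sided bound for the speed, which comes from the Riccati equations for the gradients of the Riemann invariants, with an energy estimate in the subsonic region.
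\end{abstract}

\maketitle

\section{Introduction and Main Results}

Steady potential flow is the classical model for the motion of air around a wing section at speeds close to that of sound (e.g.\ \cite{Bers58,Chen}). For a polytropic gas with adiabatic exponent $\gamma>1$, the normalized equations in the plane are
\begin{equation}\label{eq:flow}
\operatorname{div}(\rho u)=0,\qquad \operatorname{curl}u=0,\qquad
\rho=\Big(1-\frac{\gamma-1}{2}\,q^2\Big)^{\frac1{\gamma-1}},
\end{equation}
where $u=q(\cos\theta,\sin\theta)$ is the velocity and $\rho$ is the density. The speed $q$ is at most $\qm=\sqrt{2/(\gamma-1)}$. The system is elliptic where the Mach number $M=q\rho^{-(\gamma-1)/2}$ is less than $1$, and hyperbolic where it is greater than $1$. The mass flux $j=\rho q$ attains its maximum $j_*$ at the sonic speed $q_*=\sqrt{2/(\gamma+1)}$.

For a given smooth profile, subsonic flows exist as long as the Mach number $M_\infty$ at infinity stays below a critical value \cite{Shiffman,Bers54}. Gilbarg and Shiffman \cite{GS} identified the symmetric bodies of prescribed thickness for which this value is largest. Above the critical value, supersonic regions appear, and one asks whether the flow can remain free of shocks. This question is known as the transonic controversy; see \cite{Bers58,Chen} for its history.

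Nikolskii and Taganov \cite{NT} found monotonicity laws for a supersonic region attached to the profile, and used them to exclude straight pieces of the wall from such a region. Friedrichs \cite{Friedrichs} showed that smooth flows past profiles of bounded curvature do not break down through a limiting line. Morawetz \cite{Morawetz} proved that a shock-free transonic flow is destroyed by arbitrarily small changes of the profile. In the opposite direction, shock-free transonic airfoils can be designed by the hodograph method \cite{BGK}.

These results leave open whether every profile must eventually produce a shock as $M_\infty$ increases towards $1$. Morawetz's theorems concern perturbations of a given smooth flow, and the comparison method of \cite{GS} requires the flow to be subsonic. We know of no earlier theorem that excludes shock-free flows past a given strictly convex profile, even the circle, on an interval of subsonic Mach numbers. Nor do we know of an earlier bound for the thickness of shock-free airfoils at a given Mach number. In this paper we settle both questions, with the optimal dependence on $1-M_\infty$.

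We need a few definitions. A \emph{profile} is a compact connected set $P\subset\R^2$ with connected complement. Its diameter is denoted by $d(P)$, and its \emph{frontal height} is
\[
h(P):=\max_Px_2-\min_Px_2 .
\]
A \emph{flow past $P$} is a weak solution $u$ of \eqref{eq:flow} in $\R^2\setminus P$ with the following two properties. First, no mass enters $P$. This means that there is a Lipschitz function $\psi$ on $\R^2$ such that
\begin{equation}\label{eq:psi}
\rho u=(\partial_2\psi,-\partial_1\psi)\ \text{ a.e.\ in }\R^2\setminus P,\qquad \psi=0\ \text{ on }P .
\end{equation}
Second,
\begin{equation}\label{eq:far}
u(x)\to u_\infty=(q_\infty,0)\ \text{ as }|x|\to\infty,\qquad 0<q_\infty<\qm .
\end{equation}
The flow is \emph{classical} in an open set if $u$ is $C^1$ and $\rho>0$ there. It is \emph{shock-free} if it is classical in $\R^2\setminus P$. The circulation of $u$ along large circles is denoted by $\Gamma$.

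Our main result is the following.

\begin{thm}\label{thm:main}
There is a constant $C_0$, depending only on $\gamma$, such that every shock-free flow past a profile $P$ has the following properties.
\begin{itemize}
\item[(a)] If $M_\infty\le1$, then
\[
h(P)\le C_0\,d(P)\,(1-M_\infty)^{3/2}\quad\text{and}\quad|\Gamma|\le C_0\,d(P)\,(1-M_\infty).
\]
\item[(b)] If $M_\infty>1$, then $h(P)=0$.
\end{itemize}
In particular, a profile with $h(P)>0$ admits no shock-free flow with
\[
M_\infty>1-\Big(\frac{h(P)}{C_0\,d(P)}\Big)^{2/3}.
\]
\end{thm}

Part (b) is what the classical theory of supersonic flow predicts. Its short proof is included in Section \ref{sec:super} so that all speeds are covered. Part (a) is a special case of the next theorem, in which shocks are allowed near the profile.

\begin{thm}\label{thm:disc}
Consider a flow past $P$ with $M_\infty\le1$. Suppose that it is classical outside a closed disc of radius $R$ which contains $P$. Then
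\begin{equation}\label{eq:main}
h(P)\le C_0R\,(1-M_\infty)^{3/2}\quad\text{and}\quad|\Gamma|\le C_0R\,(1-M_\infty).
\end{equation}
\end{thm}

We prove Theorem \ref{thm:disc} in Section \ref{sec:sub}.

\begin{remark}
For a fixed profile with $h(P)>0$, Theorem \ref{thm:disc} shows that the set where the flow is not classical reaches a distance of order at least $h(P)(1-M_\infty)^{-3/2}$ as $M_\infty\nearrow1$. For $M_\infty=1$ this set is unbounded.
\end{remark}

\begin{remark}
Inside the disc, the proof uses only that $|\nabla\psi|\le j_*$ and that $\psi$ is constant on $P$. No entropy condition or Kutta condition is involved, and the disc may contain further bodies. Since $h(P)$ is measured across the stream, \eqref{eq:main} limits the angle of attack as well as the thickness.
\end{remark}

The powers in \eqref{eq:main} agree with von K\'arm\'an's similarity law \cite{Karman}, which was derived formally for thin profiles. Our last theorem shows that the power $3/2$ cannot be increased.

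\begin{thm}\label{thm:sharp}
There are constants $c_0>0$ and $M_0<1$, depending only on $\gamma$, with the following property. For every $M_\infty\in[M_0,1)$ there exist a profile $P$ and a shock-free flow past $P$, with Mach number $M_\infty$ at infinity, such that
\[
h(P)\ge c_0\,d(P)\,(1-M_\infty)^{3/2}>0 .
\]
\end{thm}

The flows in Theorem \ref{thm:sharp} are constructed in Section \ref{sec:sharp}.

\begin{remark}
These flows are subsonic everywhere. Hence, near the speed of sound, admitting supersonic regions improves the best possible ratio $h(P)/d(P)$ by at most a bounded factor. We do not determine the best value of $C_0$, and we do not prove that the bound for $\Gamma$ is optimal.
\end{remark}

\begin{remark}
The weighted gradients of Riemann invariants used below are due to Lax \cite{Lax}. Cheng, Qu and Xie \cite{CQX} combined the bounds that the absence of blow-up imposes on such gradients with an energy integral, in order to control the amplitude of rotating shallow water waves. Our proof pairs two ingredients of the same kind. Bialy \cite{Bialy} applied Lax's method to periodic solutions of a $p$-system of mixed type, and he treated the elliptic case by integrating a concave function of the solution. The signs in Lemma \ref{lem:sign} correspond to the monotonicity laws of \cite{NT}.
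\end{remark}

In Section \ref{sec:Rie} we pass to the potential plane, locate the supersonic region, and bound the speed there. In Section \ref{sec:non} we show by an energy estimate that the flow is nearly uniform on a suitable curve around the profile. The inequality $j\le j_*$ then leaves little room for an obstacle inside this curve. Section \ref{sec:sharp} deals with optimality. The global properties of the potential plane are established in Appendix \ref{sec:app}. The letters $c$ and $C$ denote positive constants that depend only on $\gamma$.

\section{Riemann Invariants and the Supersonic Region}\label{sec:Rie}

Let $\varphi$ be the velocity potential, $d\varphi=u\cdot dx$. It is defined up to multiples of $\Gamma$. Where the flow is classical and $q>0$, the pair $(\varphi,\psi)$ is a system of $C^2$ local coordinates, and
\begin{equation}\label{eq:dx}
dx_1+i\,dx_2=e^{i\theta}\Big(\frac{d\varphi}{q}+i\,\frac{d\psi}{j}\Big).
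\end{equation}
We use Chaplygin's variables
\[
\sigma:=\int_q^{q_*}\frac{\rho(t)}{t}\,dt,\qquad K(\sigma):=\frac{1-M^2}{\rho^2}.
\]
The flow is subsonic where $\sigma>0$ and supersonic where $\sigma<0$. From $q\rho'(q)=-M^2\rho$ one finds
\begin{equation}\label{eq:K}
\frac{d}{d\sigma}\frac1q=\frac1j,\qquad \frac{d}{d\sigma}\frac1j=\frac Kq,\qquad K(0)=0,\qquad K'(\sigma)=\frac{(\gamma+1)M^4}{\rho^3}>0 .
\end{equation}
In particular $K'\ge2$ for $\sigma\le0$. The system \eqref{eq:flow} says that the right side of \eqref{eq:dx} is a closed form. By \eqref{eq:K}, this is equivalent to
\begin{equation}\label{eq:chap}
\theta_\varphi=-\sigma_\psi,\qquad\theta_\psi=K(\sigma)\,\sigma_\varphi .
\end{equation}

Let $H\subset\R^2$ be a closed set near which the flow is classical and $q>0$. We call $H$ a \emph{flow half-plane} if a branch of $(\varphi,\psi)$ maps it diffeomorphically onto one of the sets
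\[
\{\psi\ge b\},\qquad\{\psi\le b\},\qquad\{\varphi\ge a\},\qquad\{\varphi\le a\}.
\]
Accordingly, $H$ is called \emph{upper}, \emph{lower}, \emph{right} or \emph{left}, and we identify it with its image. By \eqref{eq:far} and continuity, $\sup_Hq<\qm$. On $H$ we always take the branch of $\theta$ that tends to $0$ at infinity. The following proposition is proved in Appendix \ref{sec:app}.

\begin{prop}\label{prop:chart}
{\rm(a)} Under the assumptions of Theorem \ref{thm:disc}, let $L:=30\,\qm R$. There are four flow half-planes, one of each kind, with the following properties. Opposite ones are disjoint, and adjacent ones meet in a coordinate quadrant. Their union $E$ is the closed exterior of a Jordan curve that surrounds $P$. This curve consists of one segment of the boundary of each half-plane, and each of the four segments has length at most $L$ in the coordinates $(\varphi,\psi)$.

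{\rm(b)} For every shock-free flow past $P$ and every $\varepsilon>0$, there are flow half-planes $\{\psi\ge b_+\}$ and $\{\psi\le b_-\}$ such that $P$ lies between them and $0<b_+-b_-<\varepsilon$.
\end{prop}

\subsection{Equations along the characteristics}
In the supersonic region we set
\[
\lambda:=\sqrt{-K(\sigma)},\qquad\nu:=\int_\sigma^0\sqrt{-K(t)}\,dt .
\]
Then $\lambda$ is an increasing function of $\nu$, with $d\lambda/d\nu=K'/(2\lambda^2)$. The Riemann invariants, the characteristic fields and the weighted gradients are
\[
r_\pm:=\theta\pm\nu,\qquad D_\pm:=\partial_\psi\mp\lambda\,\partial_\varphi,\qquad Z_\pm:=\lambda^{1/2}\,\partial_\varphi r_\pm .
\]

\begin{lem}\label{lem:ric}
In the supersonic part of a classical flow, $Z_\pm$ is differentiable along the integral curves of $D_\pm$, and
\begin{equation}\label{eq:ric}
D_\pm r_\pm=0,\qquad D_\pm\nu=\lambda^{1/2}Z_\mp,\qquad D_\pm Z_\pm=\frac{K'(\sigma)}{4\lambda^{5/2}}\,Z_\pm^2 .
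\end{equation}
\end{lem}

\begin{proof}
The first identity is a restatement of \eqref{eq:chap}. The second follows from it, because $2\nu=r_+-r_-$.

Let $\varphi=\Phi(\psi,\alpha)$ be the local flow of $D_\pm$. Since $\lambda$ is $C^1$, the derivative $\Phi_\alpha$ exists and solves $\partial_\psi\Phi_\alpha=\mp\lambda_\varphi\Phi_\alpha$. By the first identity, $\Phi_\alpha\,\partial_\varphi r_\pm$ is constant along each integral curve. Hence
\[
D_\pm(\partial_\varphi r_\pm)=\pm\lambda_\varphi\,\partial_\varphi r_\pm
=\frac12\frac{d\lambda}{d\nu}\,(\partial_\varphi r_\pm-\partial_\varphi r_\mp)\,\partial_\varphi r_\pm .
\]
The second identity gives $D_\pm\log\lambda^{1/2}=\frac12\frac{d\lambda}{d\nu}\partial_\varphi r_\mp$. The mixed terms therefore cancel in $D_\pm Z_\pm$, and the third identity follows.
\end{proof}

\begin{lem}\label{lem:sign}
At every supersonic point of a flow half-plane $H$ we have
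\[
\begin{aligned}
&Z_+\le0,\ Z_-\le0\quad\text{if $H$ is upper},\qquad&&Z_+\ge0,\ Z_-\ge0\quad\text{if $H$ is lower},\\
&Z_+\ge0,\ Z_-\le0\quad\text{if $H$ is right},\qquad&&Z_+\le0,\ Z_-\ge0\quad\text{if $H$ is left}.
\end{aligned}
\]
\end{lem}

\begin{proof}
Let $(D,Z)$ be either of the pairs $(D_\pm,Z_\pm)$. Choose $\iota\in\{1,-1\}$ so that $\iota D$ points away from the boundary line of $H$. All eight inequalities assert that $\iota Z\le0$.

Suppose that $\iota Z>0$ at some supersonic point. Follow the integral curve of $\iota D$ from this point as long as it is supersonic. The curve stays in $H$, where $\lambda$ is bounded, and $K'\ge2$ along it. By \eqref{eq:ric}, the function $z=\iota Z$ satisfies $z'\ge\kappa z^2$ along the curve, for some $\kappa>0$. Thus $z$ increases and the parameter interval is finite. Since $\lambda$ is bounded, the curve converges to a point of $H$, and by maximality this point is sonic. However, $\theta$ and $\sigma$ are $C^1$ near this point, so
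\[
|Z|\le\lambda^{1/2}\big(|\theta_\varphi|+\lambda|\sigma_\varphi|\big)\to0
\]
along the curve. This is impossible for a positive increasing function.
\end{proof}

\subsection{Upper bound for the speed}
We now work in the setting of Proposition \ref{prop:chart}(a). In the left and right half-planes, let $\xi$ be the distance to the boundary line, measured by $\varphi$. In the upper and lower half-planes, let $\eta$ be the distance to the boundary line, measured by $\psi$. Extend $\xi$ and $\eta$ by zero. They are then continuous on $\R^2$ and vanish on $P$, and $\xi+\eta\to\infty$ as $|x|\to\infty$.

\begin{prop}\label{prop:speed}
Under the assumptions of Theorem \ref{thm:disc},
\[
\sigma\ge0\quad\text{where }\xi>0,\qquad K(\sigma)\ge-\frac{L^2}{4\eta^2}\quad\text{where }\eta>0 .
\]
\end{prop}

\begin{proof}
Suppose that the right half-plane contains a supersonic point. The forward integral curve of $D_-$ from this point stays in the half-plane. By \eqref{eq:ric} and Lemma \ref{lem:sign}, $\nu$ is nondecreasing along it. Hence the curve runs to infinity with $\nu$ bounded away from $0$. This contradicts $M_\infty\le1$. In the left half-plane we argue in the same way with $D_+$.

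Now take a supersonic point of the upper half-plane, with values $\lambda_0$ and $\eta_0$. Follow both characteristics from this point in the direction of decreasing $\psi$. By \eqref{eq:ric} and Lemma \ref{lem:sign}, $\nu$ is nondecreasing along both of them. They therefore reach the boundary line, and $\lambda\ge\lambda_0$ all the way. The values of $\varphi$ at their endpoints differ by at least $2\lambda_0\eta_0$. Both endpoints are supersonic, so they lie on the segment between the left and right half-planes. This gives $2\lambda_0\eta_0\le L$. The lower half-plane is symmetric.
\end{proof}

\section{Nonexistence of Shock-Free Flows}\label{sec:non}

In Sections \ref{sec:energy} and \ref{sec:sub} we keep the assumptions of Theorem \ref{thm:disc}. Given a parameter $0<\delta\le1$, we introduce the scaled variables
\begin{equation}\label{eq:scale}
X=\frac\varphi L,\quad Y=\frac{\delta\psi}L,\quad v=\frac\sigma{\delta^2},\quad\Theta=\frac\theta{\delta^3},\quad k(v)=\frac{K(\delta^2v)}{\delta^2}.
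\end{equation}
The coordinates of the four half-planes differ by translations. Thus $\partial_X$, $\partial_Y$ and $dX\,dY$ are defined on all of $E$. The function $\Theta$ is single valued on $E$, because its four branches tend to $0$ at infinity. In this section, gradients, lengths and areas refer to $(X,Y)$. The system \eqref{eq:chap} becomes
\begin{equation}\label{eq:scaled}
\Theta_X=-v_Y,\qquad\Theta_Y=k(v)\,v_X .
\end{equation}
By \eqref{eq:K} we have, uniformly in $\delta$,
\begin{equation}\label{eq:k}
c\,v\le k(v)\le Cv\quad\text{for }0\le v\le3,\qquad k(v)\le2v\quad\text{for }v\le0 .
\end{equation}

Define
\[
s:=\frac{\max\{\xi,\delta\eta\}}{L},\qquad\cC_t:=\{s=t\},\qquad E_t:=\{s\ge t\}\qquad(t\ge1).
\]
The set $\cC_t$ is a Jordan curve around $P$, made of four coordinate segments. Its length is at most $8t+4\le12t$. The set $E_t$ is its closed exterior, and $|\nabla s|=1$ a.e.\ in $E_1$. Proposition \ref{prop:speed} and \eqref{eq:k} give
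\begin{equation}\label{eq:lower}
k(v)\ge-\tfrac14\quad\text{and}\quad v\ge-\tfrac18\qquad\text{in }E_1 .
\end{equation}

\subsection{An energy estimate}\label{sec:energy}
We have no upper bound for $v$ yet, and the system may still change type in $E_1$. The one-sided bound \eqref{eq:lower} nevertheless controls the energy in a fixed range of subsonic speeds.

\begin{lem}\label{lem:energy}
Let $\tilde v:=\min\{2,\max\{v,\frac12\}\}$. Then
\begin{equation}\label{eq:energy}
\iint_{E_2}|\nabla\tilde v|^2\,dX\,dY\le C .
\end{equation}
Moreover, there is a constant $T_0$, depending only on $\gamma$, such that
\begin{equation}\label{eq:osc}
\osc_{\cC_{t_0}}\tilde v<\tfrac14\qquad\text{for some }t_0\in[2,T_0].
\end{equation}
\end{lem}

\begin{proof}
Fix smooth nonincreasing functions $f$ and $g$ such that
\[
\begin{gathered}
f=1\ \text{ on }(-\infty,\tfrac14],\qquad f=0\ \text{ on }[3,\infty),\qquad f'<0\ \text{ on }[\tfrac12,2],\\
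g=1\ \text{ on }[0,1],\qquad g=0\ \text{ on }[2,\infty).
\end{gathered}
\]
For $T\ge1$ let $\chi_T:=g\big(\xi/(LT)\big)\,g\big(\delta\eta/(LT)\big)$. This function is smooth in each of the four charts. Its second derivatives are bounded by $CT^{-2}$ and are supported in $\{T\le s\le2T\}$, a set of area at most $CT^2$.

Now let $T\ge2$ and $\chi:=\chi_T-\chi_1$. Then $\chi\ge0$, its support is a compact subset of $E_1$, and $\chi=1$ on $\{2\le s\le T\}$. Furthermore,
\[
\iint\big(|\chi_{XX}|+|\chi_{YY}|\big)\,dX\,dY\le C .
\]
Put $F_1(v):=\int_0^vf(t)k(t)\,dt$ and $F_2(v):=\int_0^vf(t)\,dt$. By \eqref{eq:k} and \eqref{eq:lower}, $|F_1(v)|+|F_2(v)|\le C$ in $E_1$. The identity $\iint d(\chi f(v))\wedge d\Theta=0$ and \eqref{eq:scaled} yield
\[
\begin{aligned}
-\iint\chi f'(v)\big(k(v)v_X^2+v_Y^2\big)
&=\iint f(v)\big(\chi_X\,k(v)v_X+\chi_Y\,v_Y\big)\\
&=-\iint\big(\chi_{XX}F_1(v)+\chi_{YY}F_2(v)\big)\le C .
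\end{aligned}
\]
We have $k(v)\ge c$ wherever $f'(v)\ne0$. Letting $T\to\infty$ proves \eqref{eq:energy}.

The second claim follows from the Courant--Lebesgue argument. By the Cauchy--Schwarz inequality and the coarea formula,
\[
\int_2^{T_0}\Big(\osc_{\cC_t}\tilde v\Big)^2\,\frac{dt}{12t}\le\int_2^{T_0}\!\int_{\cC_t}|\nabla\tilde v|^2\,dt\le C .
\]
If \eqref{eq:osc} fails, the left side is at least $\frac1{192}\log(T_0/2)$. This is impossible when $T_0$ is large.
\end{proof}

The next lemma is a maximum principle in the exterior of $\cC_t$. Its first part does not require ellipticity.

\begin{lem}\label{lem:range}
Let $t\ge1$. Every positive value that $v$ takes in $E_t$ is also taken on $\cC_t$. If $v>0$ in $E_t$, then every value that $\Theta$ takes in $E_t$ is also taken on $\cC_t$.
\end{lem}

\begin{proof}
The set $v(\cC_t)$ is a compact interval contained in the interval $v(E_t)$. Suppose that the first claim fails. Then there is a nondegenerate compact interval $J\subset v(E_t)\cap(0,\infty)$ that avoids both $v(\cC_t)$ and the limit of $v$ at infinity. Choose $F\in C^1(\R)$ with $F'>0$ in the interior of $J$ and $F'=0$ elsewhere. For large $T$, the function $F(v)$ is constant on $\cC_t$ and constant on $\cC_T$. Since $\Theta$ is single valued, Stokes' theorem gives
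\[
\iint_{\{t\le s\le T\}}F'(v)\big(k(v)v_X^2+v_Y^2\big)=\iint_{\{t\le s\le T\}}dF(v)\wedge d\Theta=0 .
\]
As $k>0$ on $J$, the gradient of $F(v)$ vanishes in the connected set $E_t$. This contradicts $J\subset v(E_t)$.

For the second claim we exchange the roles of $v$ and $\Theta$. Here we use that $dv\wedge d\Theta=(\Theta_X^2+\Theta_Y^2/k(v))\,dX\wedge dY$, with $k(v)>0$ throughout $E_t$.
\end{proof}

\subsection{Subsonic and sonic free streams}\label{sec:sub}
The profile enters the argument only through the following lemma.

\begin{lem}\label{lem:choke}
Let $\cC\subset E$ be a piecewise $C^1$ Jordan curve that surrounds $P$. Then
\begin{align}
h(P)&\le\int_\cC\frac{|\sin\theta|}{q}\,|d\varphi|+\Big|\frac{\cos\theta}{j}-\frac1{j_*}\Big|\,|d\psi| ,\label{eq:h}\\
\frac{|\Gamma|}{q_*}&\le\int_\cC\Big|\frac{\cos\theta}{q}-\frac1{q_*}\Big|\,|d\varphi|+\frac{|\sin\theta|}{j}\,|d\psi| .\label{eq:Gamma}
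\end{align}
\end{lem}

\begin{proof}
By \eqref{eq:psi}, $|\nabla_x\psi|\le j_*$ a.e.\ in $\R^2$. Hence $\zeta:=x_2-\psi/j_*$ is nondecreasing in $x_2$ on every vertical line. Let $p_+$ and $p_-$ be a highest and a lowest point of $P$. Then $\zeta(p_+)-\zeta(p_-)=h(P)$. The vertical rays going up from $p_+$ and down from $p_-$ both meet $\cC$. Therefore
\[
h(P)\le\osc_\cC\zeta\le\int_\cC|d\zeta| ,
\]
and \eqref{eq:h} follows from the imaginary part of \eqref{eq:dx}. For \eqref{eq:Gamma}, write $\Gamma/q_*=\oint_\cC(d\varphi/q_*-dx_1)$ and use the real part of \eqref{eq:dx}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Let $M_0<1$ be the Mach number at which $\sigma=1$, and let $\sigma_\infty$ be the limit of $\sigma$ at infinity. If $M_\infty<M_0$, then \eqref{eq:main} follows from the trivial bounds $h(P)\le2R$ and $|\Gamma|\le4\pi R\qm$. So let $M_0\le M_\infty\le1$. In this range
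\begin{equation}\label{eq:sigmaM}
c\,(1-M_\infty)\le\sigma_\infty\le C(1-M_\infty).
\end{equation}

\emph{Case 1: $M_\infty<1$.} We take $\delta=\sqrt{\sigma_\infty}$, so that $v\to1$ at infinity. Let $t_0$ be as in \eqref{eq:osc}. By Lemma \ref{lem:range}, the compact interval $v(\cC_{t_0})$ contains $1$. By \eqref{eq:osc}, it lies in $(\frac34,\frac54)$. Since $v(E_{t_0})$ is an interval, Lemma \ref{lem:range} now gives
\begin{equation}\label{eq:vbound}
\tfrac34<v<\tfrac54\qquad\text{in }E_{t_0}.
\end{equation}
Thus $\tilde v=v$ in $E_{t_0}$, and \eqref{eq:scaled}, \eqref{eq:k} and \eqref{eq:energy} imply $\iint_{E_{t_0}}|\nabla\Theta|^2\le C$. As in the proof of \eqref{eq:osc}, there is $t_1\in[t_0,2t_0]$ with $\osc_{\cC_{t_1}}\Theta\le C$. Since $\Theta\to0$ at infinity, the second part of Lemma \ref{lem:range} shows that $\Theta$ has a zero on $\cC_{t_1}$.

Recall that $t_1\le2T_0$. In the original variables, we have shown that on $\cC=\cC_{t_1}$
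\[
0<\sigma\le\tfrac54\delta^2,\qquad|\theta|\le C\delta^3,\qquad\int_\cC|d\varphi|\le CL,\qquad\int_\cC|d\psi|\le\frac{CL}\delta .
\]
On this curve $q,j\ge c$. By \eqref{eq:K}, we also have $|1/q-1/q_*|\le C\delta^2$ and $|1/j-1/j_*|\le C\delta^4$ there. Lemma \ref{lem:choke} yields
\[
h(P)\le CL\big(\delta^3+\delta^4\cdot\delta^{-1}\big)\le CL\delta^3,\qquad
|\Gamma|\le CL\big(\delta^2+\delta^3\cdot\delta^{-1}\big)\le CL\delta^2 .
\]
In view of \eqref{eq:sigmaM}, this proves \eqref{eq:main}.

\emph{Case 2: $M_\infty=1$.} Let $\delta\in(0,1]$ be arbitrary. Now $v\to0$ at infinity. We claim that $v<1$ in $E_{t_0}$. Otherwise $v(E_{t_0})$ contains $(0,1]$. By Lemma \ref{lem:range}, so does $v(\cC_{t_0})$, which contradicts \eqref{eq:osc}.

In particular $\sigma<\delta^2$ on the set $\{\xi\ge T_0L\}$, and this set does not depend on $\delta$. We let $\delta\to0$ and use Proposition \ref{prop:speed} to get $\sigma=0$ on $\{\xi\ge T_0L\}$. By \eqref{eq:chap} and \eqref{eq:far}, also $\theta=0$ there.

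Apply Lemma \ref{lem:choke} to the curve $\{\max(\xi/(T_0L),\eta/N)=1\}$. Its two sides $\xi=T_0L$ contribute nothing to \eqref{eq:h} and \eqref{eq:Gamma}. On the two sides $\eta=N$ we have $d\psi=0$, and $\int|d\varphi|$ does not depend on $N$. On these sides $(\theta,q)\to(0,q_*)$ uniformly as $N\to\infty$. Hence $h(P)=0$ and $\Gamma=0$.
\end{proof}

\subsection{Supersonic free streams}\label{sec:super}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For every $R>d(P)$, the profile lies in a closed disc of radius $R$. Hence (a) follows from Theorem \ref{thm:disc}.

Let $M_\infty>1$, and take the half-planes of Proposition \ref{prop:chart}(b). Suppose that a whole line $\{\psi=b\}$ of the upper half-plane is supersonic. By Lemma \ref{lem:sign}, both $r_+$ and $r_-$ are monotone on this line. By \eqref{eq:far}, each of them has the same limit at the two ends. Hence $u=u_\infty$ on the line.

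Consequently, the set of such $b$ is closed in $[b_+,\infty)$. By \eqref{eq:far} and continuity, it is also relatively open and contains all large $b$. Thus $u=u_\infty$ in the whole upper half-plane, and likewise in the lower one. Their boundaries are therefore horizontal straight lines. Computing the mass flux between them as $x_1\to-\infty$, we find that their distance is $(b_+-b_-)/j(q_\infty)$. So $h(P)\le\varepsilon/j(q_\infty)$ for every $\varepsilon>0$.
\end{proof}

\section{Thin Profiles and Optimality}\label{sec:sharp}

This section is devoted to Theorem \ref{thm:sharp}. Let $M_0\le M_\infty<1$, and use the scaling \eqref{eq:scale} with $L=1$ and $\delta=\sqrt{\sigma_\infty}$. Put
\[
w:=v-1,\qquad k_1:=k(1)\in[c,C],\qquad n(w):=\int_0^w\big(k(1+t)-k_1\big)\,dt .
\]
Then $n(0)=n'(0)=0$, and the $C^3$ norm of $n$ on $[-\frac12,\frac12]$ is bounded independently of $\delta$. The system \eqref{eq:scaled} takes the form
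\begin{equation}\label{eq:w}
\Theta_X+w_Y=0,\qquad\Theta_Y-k_1w_X=\partial_Xn(w).
\end{equation}

Fix a smooth even function $G$, supported in $[-1,1]$, with $G'>0$ on $(-1,0)$. Let $\Lambda:=k_1\partial_X^2+\partial_Y^2$, and let $V$ be the bounded solution of $\Lambda V=0$ in $\{Y>0\}$ with $V(X,0)=G(X)$. Extend $\Theta_0:=V_X$ as an odd function of $Y$, and $w_0:=V_Y/k_1$ as an even one. Outside the slit $S:=[-1,1]\times\{0\}$, this pair solves \eqref{eq:w} with $n$ replaced by $0$. Both functions are $O((X^2+Y^2)^{-1})$ at infinity.

Let $\mathcal B$ be the Banach algebra of bounded functions in $L^2(\R^2)$ that are H\"older continuous with exponent $\frac12$. Its elements tend to $0$ at infinity, and $\|w_0\|_{\mathcal B}\le C$. The singular integral operators $\partial_X^2\Lambda^{-1}$ and $\partial_X\partial_Y\Lambda^{-1}$ have norm at most $C$ on $\mathcal B$. On the ball of radius $\frac12$ in $\mathcal B$,
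\[
\|n(w)-n(\bar w)\|_{\mathcal B}\le C\big(\|w\|_{\mathcal B}+\|\bar w\|_{\mathcal B}\big)\|w-\bar w\|_{\mathcal B}.
\]
Fix a sufficiently small $\tau>0$, depending only on $\gamma$. The contraction principle gives a solution of
\[
w=\tau w_0-\partial_X^2\Lambda^{-1}n(w),\qquad\|w\|_{\mathcal B}\le C\tau ,
\]
which is even in $X$ and in $Y$. Set $\Theta:=\tau\Theta_0+\partial_X\partial_Y\Lambda^{-1}n(w)$. The last term is continuous and odd in $Y$, so
\begin{equation}\label{eq:trace}
\Theta(X,0+)=\tau G'(X).
\end{equation}

The pair $(\Theta,w)$ solves \eqref{eq:w} outside $S$ in the sense of distributions. Locally we can write $(w,-\Theta)=\nabla\Phi$. Then $\Phi$ is a $C^{1,1/2}$ weak solution of the uniformly elliptic equation $\partial_X(k_1\Phi_X+n(\Phi_X))+\Phi_{YY}=0$. Hence $\Theta$ and $w$ are smooth outside $S$. We have obtained a subsonic solution of \eqref{eq:chap} that tends to $(\theta,\sigma)=(0,\sigma_\infty)$ at infinity.

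It remains to return to the physical plane. Integrate the closed form \eqref{eq:dx} in $\{\psi\ge0\}$. The differential of the resulting map is within $C\tau$ of the constant matrix $\operatorname{diag}(1/q_\infty,1/j(q_\infty))$. The map is therefore a bi-Lipschitz diffeomorphism onto the region above a graph. On $\{\psi=0\}$, \eqref{eq:trace} gives
\[
dx_2=\frac{\sin(\tau\delta^3G'(\varphi))}{q}\,d\varphi ,
\]
and $q$ is even in $\varphi$. After a translation, the graph thus coincides with the $x_1$-axis, except for one bump. This bump has length at most $C$ and height between $c\tau\delta^3$ and $C$.

Let $P$ be the closed region between the bump and its mirror image in the $x_1$-axis. Extend the flow to the lower side by reflection. It is classical across the axis outside $P$, since $(\Theta,w)$ is smooth outside $S$. We have constructed a shock-free flow past $P$ with $d(P)\le C$ and $h(P)\ge c\tau\delta^3$. By \eqref{eq:sigmaM}, this proves Theorem \ref{thm:sharp}. \qed

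\appendix
\section{The potential plane for flows past a profile}\label{sec:app}

Here we prove Proposition \ref{prop:chart}. Some care is needed, because the flow may have closed streamlines and stagnation points away from the profile.

In case (a), let $D$ be the closed disc of radius $2R$ concentric with the given disc. In case (b), let $D=P$. In both cases $D$ is compact and connected. Choose a square $Q=[-r,r]^2\supset D$ outside which $|u-u_\infty|<q_\infty/10$ and $\rho>\rho(q_\infty)/2$. Outside $Q$, streamlines satisfy $|dx_2/dx_1|\le\frac19$ and equipotential lines satisfy $|dx_1/dx_2|\le\frac19$.

Near a stagnation point, $\varphi$ solves an analytic elliptic equation, so it is analytic. The set of points near which $u$ vanishes identically is therefore open and closed in the connected exterior region where the flow is classical. By \eqref{eq:far}, this set is empty. At a stagnation point, the lowest nonconstant term in the Taylor series of $\varphi$ is then a harmonic polynomial of some degree $m\ge2$. Hence stagnation points are isolated, and each has index $1-m<0$.

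By a \emph{free line} we mean a streamline or an equipotential line that avoids $D$ and the stagnation points, and that tends to infinity at both ends. A free line divides the plane into two sides, one of which contains $D$.

\begin{lem}\label{lem:half}
The closed side $H$ of a free line that does not contain $D$ is a flow half-plane.
\end{lem}

\begin{proof}
Suppose that the line is a streamline and that $H$ is its upper side. The other cases differ only by a rotation of the picture. For $r'>r$, the part of the line in $\{|x_1|\le r'\}$ is a single compact arc. Close it to a Jordan curve in $H$ by two vertical segments and one high horizontal segment, all outside $Q$.

The four exterior angles of this curve add up to $2\pi$, with an error less than $\pi/2$. By the theorem of turning tangents, the direction of $u$ changes by less than $\pi/2$ between the two ends of the arc. It also changes by less than $\pi/2$ along the three segments. So the winding number of $u$ is zero, and the curve encloses no stagnation point. Such curves exhaust $H$, hence $q>0$ in $H$.

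The set $H$ is simply connected, so $\varphi$ is single valued on it. By \eqref{eq:far}, $q$ and $j$ have positive lower bounds on $H$. The flat metric $d\varphi^2+d\psi^2$ is therefore complete on $H$, and the boundary is a geodesic. The double of $H$ is a complete, simply connected flat surface, that is, a Euclidean plane. It follows that the local isometry $(\varphi,\psi)$ maps $H$ bijectively onto a half-plane.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chart}]
\emph{Step 1: streamlines.} Call $b\in\R$ exceptional if it is a value of $\psi$ on $D$ or at a stagnation point outside $D$. The exceptional values form a set of measure at most $4Rj_*$ in case (a), and a countable set in case (b).

For any other $b$, the level set $\{\psi=b\}$ is a closed one dimensional submanifold of $\R^2$. Outside $Q$, the derivative $\partial_2\psi$ has a positive lower bound. Hence the part of the level set in $\{|x_1|\le r\}$ is bounded, and the rest consists of one graph over $\{x_1<-r\}$ and one graph over $\{x_1>r\}$. The level set thus has exactly one unbounded component $\ell_b$, which is a free line.

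The lines $\ell_b$ are disjoint and are ordered from bottom to top as $b$ increases. They pass above $D$ for large $b$, and below $D$ for large $-b$. Between the supremum of the levels that pass below and the infimum of those that pass above, all values are exceptional. We can therefore choose $b_-<b_+$ such that $D$ lies between $\ell_{b_-}$ and $\ell_{b_+}$, with $b_+-b_-\le L$ in case (a) and $b_+-b_-<\varepsilon$ in case (b). Lemma \ref{lem:half} provides the upper and lower half-planes. This proves (b).

\emph{Step 2: equipotential lines.} From now on we are in case (a). Fix a branch of $\varphi$ in the upper half-plane. For $a\in\R$, let $m_a$ be the equipotential line that contains the ray $\{\varphi=a,\ \psi\ge b_+\}$. Follow it in the direction of decreasing $\psi$. Suppose that it does not meet $D$. Since $\psi$ is strictly monotone along equipotential lines, each of its limit points is a stagnation point. Hence it either converges to a stagnation point or is a free line.

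Call $a$ exceptional if $m_a$ is not a free line. Recall that $\varphi$ is defined modulo $\Gamma$ and is constant along $m_a$. Thus only countably many $m_a$ converge to stagnation points. If $m_a$ first meets $\partial D$ tangentially, then $a$ is, modulo $\Gamma$, a critical value of $\varphi|_{\partial D}$. By Sard's theorem, these $a$ form a null set. The values of $a$ for which $m_a$ first meets $\partial D$ transversally form an open set. On it, the point of contact $p(a)$ is an injective $C^1$ function with $d\varphi(p'(a))=1$. Altogether, the exceptional set has measure at most
\[
\int_{\partial D}|d\varphi|\le4\pi R\qm .
\]

The free lines $m_a$ are disjoint and are ordered from left to right as $a$ increases. By the slope bounds outside $Q$, the line $m_a$ avoids $Q$ when $|a|$ is large. It passes to the right of $D$ for large $a$, and to the left for large $-a$. As in Step 1, we find free lines $m_{a_-}$ and $m_{a_+}$ with $D$ between them and $0<a_+-a_-\le5\pi R\qm$. Lemma \ref{lem:half} provides the left and right half-planes.

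\emph{Step 3: the four half-planes.} In the left and right half-planes, the rays $\{\psi=b_\pm\}$ are unbounded streamlines, so they belong to $\ell_{b_\pm}$. Since $\psi$ is strictly monotone on $m_{a_\pm}$, each of these two lines crosses each of $\ell_{b_\pm}$ exactly once. Hence adjacent half-planes meet in a quadrant. Opposite ones are disjoint by construction. The four segments between the crossing points form a Jordan curve around $D$, and its closed exterior is the union of the half-planes.

The two equipotential segments have length $b_+-b_-\le L$, and the upper segment has length $a_+-a_-$. Since the circulation along the curve is $\Gamma$, the lower segment has length at most $a_+-a_-+|\Gamma|\le9\pi R\qm\le L$. This proves (a).
\end{proof}

\end{document}
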